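\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25truemm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\im}{\operatorname{Im}}

\title{Strong corks whose involutions extend only over large 4-manifolds}
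\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every \(n\) we construct a strong cork \((Y,\tau)\) with the following property. If \(\tau\) extends as a diffeomorphism over a smooth 4-manifold \(X\) with \(\partial X=Y\) and \(H_1(X;\Z_2)=0\), then \(b^+(X)>n\) and \(b^-(X)>n\). We also obtain bounds for linear combinations, and deduce that strong corks are not generated, up to equivariant homology cobordism, by symmetric Mazur corks. The proof is a mod 2 count of instantons of very small energy on manifolds with prism ends.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{cork} is a compact contractible 4-manifold \(C\) with a boundary diffeomorphism \(\tau\) that extends to no diffeomorphism of \(C\). The first example is due to Akbulut \cite{Akb}. An extension as a homeomorphism always exists \cite{Fre}, and regluing corks accounts for all exotic structures on closed simply connected 4-manifolds \cite{CFHS,Mat}.

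Lin, Ruberman and Saveliev \cite{LRS} showed that the failure to extend can be a property of the boundary alone. They call \((\partial C,\tau)\) a \emph{strong cork} if \(\tau\) extends over no homology ball at all. Many strong corks have since been detected with Heegaard Floer homology \cite{DHM}, families of Seiberg--Witten equations \cite{KMaT} and instantons \cite{ADMT,DMT}. Mukohara \cite{Muk} recently added large families derived from the Akbulut cork, together with their linear combinations.

By the work of Akbulut and Ruberman \cite{AR}, a strong cork turns each of its contractible fillings into an exotic pair. On the other hand, \(\tau\) always extends over a large enough 4-manifold, namely \(C\#m(S^2\times S^2)\) for some \(m\) \cite{Gom}. So the strength of a strong cork is measured by the size of the manifolds over which \(\tau\) does extend. In this paper a \emph{filling} of \(Y\) is a compact, connected, oriented smooth 4-manifold \(X\) with \(\partial X=Y\) and \(H_1(X;\Z_2)=0\). It is \emph{equivariant} if \(\tau\) extends to a diffeomorphism of \(X\). The extension need not be an involution, and it may act in any way on homology.

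\begin{question}\label{q:main}
Is there a number \(n\) such that every strong cork has an equivariant filling with \(b_2\leq n\), or at least one with \(\min(b^+,b^-)\leq n\)?
\end{question}

The closest earlier results are the following.
\begin{enumerate}
\item Alfieri, Dai, Mallick and Taniguchi \cite[Theorem 1.2, Corollary 1.3]{ADMT} found a cork with no negative-definite equivariant filling, and with no positive-definite one on whose homology the extension acts by \(\pm1\). It has no equivariant filling with \(b_2\leq1\). Their invariant \(r_s\), which is also used in \cite{Muk}, is monotone only under definite cobordisms.
\item Kang \cite{Kan} found a cork \((C,\tau)\) for which the single filling \(C\#(S^2\times S^2)\) is not equivariant.
\item There are constraints on indefinite fillings when the extension is itself required to be an involution \cite{KMiT,BH}. They do not apply to diffeomorphisms.
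\item Daemi, Liu and Miller Eismeier \cite{DLM} proved that Fr{\o}yshov's invariant \(q_3\) \cite{Fro} bounds \(b^\pm\) for all fillings of a homology sphere. This invariant ignores \(\tau\) and vanishes on the boundary of a cork.
\end{enumerate}

\subsection{Main results}
We answer Question \ref{q:main} in the negative.

\begin{theorem}\label{thm:main}
For every \(n\geq0\) there is a strong cork \((Y,\tau)\) such that every equivariant filling \(X\) of \(Y\) satisfies
\[
b^+(X)>n\quad\text{and}\quad b^-(X)>n.
\]
\end{theorem}

Apart from \(H_1(X;\Z_2)=0\), nothing is assumed about the fundamental group or the intersection form of \(X\). The building blocks are homology spheres \((Y_{n,\ell},\tau)\), defined in Section \ref{sec:links}. They are \((+1)\)-surgeries on 2-periodic slice links, so they bound contractible manifolds. The links are modelled on the two slice disks of the knot \(\overline{9}_{46}\), whose \((+1)\)-surgery is the boundary of the Akbulut cork.

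\begin{theorem}\label{thm:Y}
Let \(n\geq0\), and let \(\mathcal M\) be a finite set of homology spheres with orientation-preserving involutions. There is an \(\ell_0\) with the following property. If \(\ell\geq\ell_0\) and \(M\) is a possibly empty disjoint union of copies of members of \(\mathcal M\), then every equivariant filling \(X\) of \(Y_{n,\ell}\sqcup M\) has \(b^+(X)>n\).
\end{theorem}

The extra boundary \(M\) lets us treat linear combinations. For \(a<0\) we write \(aY\) for the equivariant sum of \(|a|\) copies of \(-Y\).

\begin{theorem}\label{thm:comb}
There is a sequence of strong corks \((Y_j,\tau)\), \(j\geq1\), such that every equivariant filling \(X\) of \(a_1Y_1\#\cdots\#a_jY_j\) has \(b^+(X)>j\) if \(a_j>0\), and \(b^-(X)>j\) if \(a_j<0\).
\end{theorem}

Call a pair \((Y,\tau)\) \emph{\(n\)-stably trivial} if \(\tau\) extends over \(B\#n(S^2\times S^2)\) for some homology ball \(B\). Every Mazur cork given by a symmetric two-component link is 1-stably trivial, because \(\tau\) extends over the trace of the 0-surgery on the link. This covers the Akbulut cork and the two-component families in \cite{Muk}.

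\begin{corollary}\label{cor:gen}
For any \(n\geq1\), no nontrivial linear combination of \(\{(Y_j,\tau)\}_{j\geq n}\) is equivariantly homology cobordant to a connected sum of \(n\)-stably trivial pairs.
\end{corollary}

Because Theorem \ref{thm:main} holds for all fillings, it yields exotic pairs from all of them.

\begin{corollary}\label{cor:exotic}
Let \((Y,\tau)\) be as in Theorem \ref{thm:main}. There is a homology cobordism \(T\) out of \(Y\) such that, for every compact contractible \(C\) bounded by \(Y\), the manifolds \(C\cup_{\mathrm{id}}T\) and \(C\cup_\tau T\) are contractible and homeomorphic. They remain non-diffeomorphic after connected sum with any closed simply connected \(X'\) with \(\min(b^+(X'),b^-(X'))\leq n\).
\end{corollary}

The special case of one \(C\) and \(X'=\#n(S^2\times S^2)\) is the subject of \cite[Question 2]{Kan}.

Here is the idea of the proof. We glue a filling \(X\) to the surgery trace, and add some summands with cylindrical ends. The result contains a submanifold \(K\), independent of \(\ell\), in which a family of loops \(u_i\) commutes with a family \(v_j\). If an almost flat \(SU(2)\)-connection is nonabelian on these loops, then either all the \(u_i\) or all the \(v_j\) have almost central holonomy. The involution exchanges the two alternatives. We count instantons of energy \(O(1/\ell)\) whose holonomy is forced to be nonabelian. An extension of \(\tau\) would make their number even. When \(b^+(X)\le n\), a cobordism to the flat connections shows that it is odd.

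Several ingredients come from earlier work. That each unit of \(b^+\) costs one factor of the non-nilpotent class \(w_3\) underlies \cite{DLM}, which builds on \cite{Fro}. Small-energy instantons attached to spherical space forms go back to Fintushel--Stern \cite{FS} and Furuta \cite{Fur}. Fixing a gluing parameter by a holonomy condition follows Donaldson \cite[\S7.3]{Don}.

Section \ref{sec:background} contains the constructions. Section \ref{sec:detect} contains the proofs, except for one calculation that is left to Section \ref{sec:appendix} (appendix). Our \(\ell_0\) comes from a compactness argument and is not explicit, which suggests the following question.

\begin{question}
Does \((Y_{n,1},\tau)\) already satisfy the conclusion of Theorem \ref{thm:Y} with \(M=\emptyset\)?
\end{question}

\section{Definitions and background}\label{sec:background}
\subsection{Strong corks}
\begin{definition}
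A \emph{strong cork} is an integer homology sphere \(Y\) that bounds a compact contractible 4-manifold, with an orientation-preserving involution \(\tau\) that extends to a diffeomorphism of no homology ball bounded by \(Y\). Two pairs are \emph{equivariantly homology cobordant} if their involutions extend to a diffeomorphism of some homology cobordism between them.
\end{definition}

Equivariant connected sums are formed at fixed points, as in \cite[\S2.1]{ADMT}. The next lemma concerns homology spheres with involutions.

\begin{lemma}\label{lem:paste}
\begin{enumerate}
\item An equivariant filling of \(Y_1\#\cdots\#Y_r\) gives one of \(Y_1\sqcup\cdots\sqcup Y_r\) with the same \(b^\pm\).
\item Gluing two equivariant fillings along one boundary component gives an equivariant filling, and \(b^\pm\) adds.
\item If \(X\) is an equivariant filling, then so is \(X\#(S^2\times S^2)\).
\end{enumerate}
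\end{lemma}
\begin{proof}
For (1), attach 3-handles along the summing spheres. The involution rotates these spheres, so it extends over the handles. Part (2) follows from the Mayer--Vietoris sequence. For (3), isotope the extension rel boundary so that it fixes a ball.
\end{proof}

\subsection{Equivariant surgery on slice links}\label{sec:links}
Fix \(n\geq0\) and \(\ell\geq1\). Put
\[
\cI=\{1,\dots,3n+1\}\times\{1,2\}\times\{+,-\},\qquad k=|\cI|=12n+4,
\]
and let \(i\mapsto i'\) be the involution of \(\cI\) that changes the sign.

Let \(\sigma\) be the rotation of \(B^4\) by \(\pi\) about a plane. On \(S^3\) it is a rotation about an unknotted axis. Choose disjoint balls \(B_i\subset S^3\), for \(i\in\cI\), that miss the axis and satisfy \(\sigma B_i=B_{i'}\). In \(B_i\) take an unknotted annulus \(A_i\) with \(\ell\) left-handed full twists, such that \(\sigma A_i=A_{i'}\). Its boundary circles \(u_i\) and \(v_i\), oriented in parallel, are unknots with linking number \(-\ell\). We name and orient them so that
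\[
\sigma u_i=v_{i'},\qquad \sigma v_i=u_{i'}.
\]

Choose a spanning arc in each \(A_i\), and join its midpoint to a point \(o\) of the axis. Do this equivariantly, so that the arcs form a tree that meets \(A_i\) only in its spanning arc. Let \(\cH\) be an invariant regular neighborhood of the tree and the \(2k\) circles. Using the tree, we regard \(u_i\) and \(v_i\) as free generators of \(\pi_1(\cH,o)\). Give the circles their Seifert framings, arranged to agree with \(A_i\) near the spanning arc. These framings identify \((\cH,\sigma)\) with a model handlebody that does not depend on \(\ell\). All choices inside \(\cH\) will be made once, in the model.

For each \((i,j)\in\cI^2\), take a parallel copy of \(u_i\) and a parallel copy of \(v_j\), and thicken each to an untwisted band. Drag a finger of the first band along the tree and plumb it to the second. This produces a punctured torus \(T_{ij}\subset\cH\) whose boundary is conjugate to a commutator of \(u_i^{\pm1}\) and \(v_j^{\pm1}\). By taking distinct parallel copies and generic fingers, we make the \(2k^2\) surfaces \(T_{ij}\) and \(\sigma T_{ij}\) pairwise disjoint. Let \(J\subset S^3\) be the boundary of their union.

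\begin{definition}
Let \(U\) be obtained from \(B^4\) by attaching \((-1)\)-framed 2-handles along \(J\). The rotation \(\sigma\) permutes the handles freely, so it extends to an involution \(\sigma\) of \(U\). We set \(Y_{n,\ell}=-\partial U\) and \(\tau=\sigma|_{\partial U}\).
\end{definition}

Thus \(Y_{n,\ell}\) is \((+1)\)-surgery on the mirror of \(J\), and the fixed set of \(\tau\) is a circle.

\begin{lemma}\label{lem:contractible}
The manifold \(Y_{n,\ell}\) bounds a compact contractible 4-manifold. Moreover, \(U\) is an equivariant filling of \(-Y_{n,\ell}\) with \(b^+=0\) and \(b^-=2k^2\).
\end{lemma}
\begin{proof}
Each of the \(2k^2\) tori contains a nonseparating curve parallel to some \(u_i\), with surface framing zero. Together these curves form a 0-framed cable of the unlink \(\bigcup u_i\), and hence an unlink. Push the tori into \(B^4\) and compress them along disjoint disks bounded by this unlink. This shows that \(J\) is slice. Attaching \((+1)\)-framed 2-handles to the exterior of the slice disks along the meridians gives a simply connected homology ball with boundary \(S^3_{-1}(J)\); compare \cite{Gor}. The last claim holds because the linking matrix is minus the identity.
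\end{proof}

\subsection{Prism manifolds}
We identify \(SU(2)=S^3\) with the unit quaternions and \(\mathfrak{su}(2)\) with \(\im\HH\). Let \(\Gamma\) be the binary dihedral group of order \(8\ell\) generated by \(e^{\pi\bi/2\ell}\) and \(\bj\). It acts on \(\HH\) by left multiplication, and we put \(\Pi=\Gamma\backslash S^3\). Give \(\HH\) the orientation \emph{opposite} to that of the complex structure defined by left multiplication by \(\bi\). Then \(\Gamma\) acts trivially on \(\Lambda^+\). We identify \(\R\times\Pi\) with \(\Gamma\backslash(\HH\setminus0)\) by \((s,q)\mapsto e^{-s}q\).

The manifold \(\Pi\) is a circle bundle over \(\mathrm{Pin}(2)\backslash S^3=\RP^2\). Collapsing the fibers at \(s=-\infty\) gives an open manifold
\[
W=\RP^2\cup(\R\times\Pi)
\]
with one end, \([0,\infty)\times\Pi\). It has \(\pi_1(W)=\Z_2\) and \(b_2(W)=0\). Its double cover is the line bundle \(\mathcal O(4\ell)\) over \(\mathbb{CP}^1\) with the orientation reversed. Hence
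\begin{equation}\label{eq:euler}
\text{the normal Euler number of }\RP^2\subset W\text{ is }-2\ell.
\end{equation}
Let \(c\subset\Pi\) be the loop \(e^{-t\bj}\), \(0\leq t\leq\pi/2\). It projects to a projective line in \(\RP^2\). Let \(\lambda\) be the nontrivial flat real line bundle on \(W\); its holonomy along \(c\) is \(-1\).

All flat connections on \(\Pi\) are nondegenerate. We need three of them: the trivial connection \(\theta_+\), the central connection \(\theta_-=\lambda\otimes\theta_+\), and the irreducible connection \(\alpha=q^{-1}dq\). The standard instanton on \(S^4\) descends to the anti-self-dual (ASD) connection
\[
I=f(s)\,q^{-1}dq,\qquad f(s)=(1+e^{-2s})^{-1},
\]
on \(\R\times\Pi\). It runs from \(\theta_+\) at \(-\infty\) to \(\alpha\) at \(+\infty\), and
\begin{equation}\label{eq:hol}
\hol_I(\{s\}\times c)=\exp\bigl(\tfrac{\pi}{2}f(s)\,\bj\bigr).
\end{equation}
The instanton \(\lambda\otimes I\) runs from \(\theta_-\) to \(\alpha\), and its holonomy is the negative of \eqref{eq:hol}. We normalize the energy as \(\cE(A)=\frac1{8\pi^2}\int|F_A|^2\), so that \(\cE(I)=1/8\ell\). The following lemma is proved in the appendix.

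\begin{lemma}\label{lem:prism}
Let \(\ell\geq2\). Suppose that a non-flat instanton on \(\R\times\Pi\) has energy less than \((4\ell-4)/8\ell\) and has limit \(\alpha\), \(\theta_+\) or \(\theta_-\) at \(+\infty\). Then it is \(I\) or \(\lambda\otimes I\), up to gauge and translation. Both are regular and lie in one-dimensional moduli spaces.
\end{lemma}

\section{Detecting strong corks}\label{sec:detect}
\subsection{A submanifold that does not depend on \(\ell\)}
Write \(B^4=B_0\cup(S^3\times[0,1])\), where \(B_0\) is a smaller ball with boundary \(S^3\times\{0\}\). Let \(K_0\subset U\) be the union of \(\cH\times[0,1]\) and the 2-handles. The framings of the handles are measured against the tori \(T_{ij}\) and \(\sigma T_{ij}\), which lie in \(\cH\). So \((K_0,\sigma)\) does not depend on \(\ell\).

Removing a thin strip around the spanning arc from \(A_i\) leaves a disk \(\Delta_i\). Its boundary \(r_i\) is a band sum of \(u_i\) and \(v_i^{-1}\). Frame \(r_i\) using the band and the Seifert framings of \(u_i\) and \(v_i\). As a framed curve in the model \(\cH\), it does not depend on \(\ell\). In \(S^3\) this framing has self-linking number \(2\operatorname{lk}(u_i,v_i^{-1})=2\ell\). Regard \(\Delta_i\) as lying in \(\partial B_0\), and push its interior into \(B_0\), equivariantly. Its normal Euler number relative to the framing of \(r_i\) is then \(2\ell\).

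For each \(i\), take the connected sum of the pair \((U,\Delta_i)\) with a copy of \((W,\RP^2)\), at a point of \(\RP^2\) off the projective line below \(c\). Also take the connected sum with a copy of \(S^1\times S^3\) for each \(i\), elsewhere in \(B_0\). We do all this in pairs \(i,i'\) exchanged by \(\sigma\), and call the result \((\widehat U,\sigma)\). It has boundary \(-Y_{n,\ell}\) and \(k\) ends modelled on \([0,\infty)\times\Pi\).

The disk \(\Delta_i\) has become a M\"obius band \(\Delta_i\#\RP^2\). By \eqref{eq:euler}, its relative normal Euler number is \(2\ell-2\ell=0\). Let \(K\) be the union of \(K_0\) and tubular neighborhoods of these \(k\) M\"obius bands, pushed slightly into the interior of \(\widehat U\). A disk bundle over a M\"obius band with orientable total space and framed boundary is determined by its relative Euler number. Therefore \emph{the oriented manifold \(K\) and its involution do not depend on \(\ell\)}.

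Move the base point \(o\) along the fixed set into the interior of \(K\). Let \(x_i\) be the projective line below \(c\) in the \(i\)th M\"obius band, joined to \(o\) through the band and the tree. We choose the based loops \(u_i,v_i,x_i\) in the interior of \(K\), independently of \(\ell\) and equivariantly. In \(\pi_1(K,o)\) we have
\begin{equation}\label{eq:rel}
[u_i,v_j]=1,\qquad x_i^2\in\langle u_i,v_i\rangle\qquad(i,j\in\cI).
\end{equation}
Fix a \(\sigma\)-invariant metric on \(K\), also independent of \(\ell\). For an \(SU(2)\)-connection \(A\) on \(K\), put
\[
D(A)=\sum_{i\in\cI}|\im\hol_A(u_i)|^2-\sum_{i\in\cI}|\im\hol_A(v_i)|^2 .
\]
This function is gauge invariant, and \(D(\sigma^*A)=-D(A)\).

\begin{lemma}\label{lem:sign}
There is an \(\epsilon_K>0\), independent of \(\ell\), with the following property. If \(A\) is ASD on \(K\), \(\cE(A)<\epsilon_K\), and \(\hol_A(x_i)^2\) and \(\hol_A(x_j)^2\) anticommute for some \(i,j\), then \(D(A)\neq0\).
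\end{lemma}
\begin{proof}
Suppose not. Uhlenbeck's compactness theorem \cite[\S4.4]{DK} then gives a flat connection on the interior of \(K\) with \(D=0\), for which some \(x_i^2\) and \(x_j^2\) anticommute. By \eqref{eq:rel}, the holonomies of the \(u\)'s and \(v\)'s generate a nonabelian group. In particular they are not all central. Since \(D=0\), some \(u_a\) and some \(v_b\) are both noncentral. By \eqref{eq:rel}, all the \(v\)'s lie in the maximal torus containing \(u_a\). All the \(u\)'s lie in the maximal torus containing \(v_b\), which is the same torus. So the group is abelian, a contradiction.
\end{proof}

\subsection{Instanton-theoretic methods}
Give each member of \(\mathcal M\) an invariant metric. The trivial connection on a homology sphere is isolated and nondegenerate. So there is an \(\epsilon_{\mathcal M}>0\) such that no non-flat instanton of energy less than \(\epsilon_{\mathcal M}\), on the cylinder over a member of \(\mathcal M\) or its reverse, has a trivial limit. From now on we assume
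\begin{equation}\label{eq:ell}
4\ell\geq k+5\qquad\text{and}\qquad\frac{k+1}{8\ell}<\min(\epsilon_K,\epsilon_{\mathcal M}).
\end{equation}
These conditions define \(\ell_0\).

Let \(X\) be a filling of \(Y_{n,\ell}\sqcup M\) with \(b^+(X)=n\). Let \(V\) be \(X\cup\widehat U\), with cylindrical ends attached along \(M\). Then \(b_1(V)=k\) and \(b^+(V)=n\). Fix a \(\sigma\)-invariant metric on \(\widehat U\) that extends the one on \(K\) and is the standard cylindrical metric on the ends.

\subsubsection*{Paths}
We choose the following paths in \(\widehat U\), in such a way that \(\sigma\) carries those with index \(i\) to those with index \(i'\).
\begin{itemize}
\item A loop \(a_i\), based at \(o\), that runs once around the \(i\)th summand \(S^1\times S^3\).
\item A ray \(\gamma_i\) that follows the base arc of \(x_i\) and then runs out the \(i\)th end along \(\R\times\{1\}\).
\item A smooth family of based loops \(x_i(s)\), \(s\geq0\), with \(x_i(0)=x_i\), obtained by sliding \(x_i\) along the annulus \(\R\times c\). For \(s\geq1\), the loop \(x_i(s)\) is \(\{s\}\times c\), joined to \(o\) along \(\gamma_i\).
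\end{itemize}
Suppose that a connection \(A\) has limit \(\alpha\) on the \(i\)th end, and choose a gauge in which it converges to \(\alpha\). Parallel transport in the adjoint bundle along \(\gamma_i\), from infinity back to \(o\), gives an element \(\Theta_i(A)\in SO(3)\). Since the stabilizer of \(\alpha\) is \(\{\pm1\}\), it depends only on the gauge at \(o\).

\subsubsection*{Parameters}
Let \(Z=\RP^{2n}\times\RP^n\) and \(E=L_1\oplus L_2\oplus(L_1\otimes L_2)\), where \(L_1\) and \(L_2\) are the two tautological line bundles. This is an oriented Euclidean bundle of rank 3. With \(y_a=w_1(L_a)\), we have \(w_3(E)=y_1y_2(y_1+y_2)\). As \(y_1^{2n+1}=y_2^{n+1}=0\), it follows that
\begin{equation}\label{eq:w3}
\langle w_3(E)^n,[Z]\rangle=\langle y_1^{2n}y_2^n,[Z]\rangle=1.
\end{equation}

Since \(\dim Z=3n\), we can cover \(Z\) by closed sets \(Z_1,\dots,Z_{3n+1}\) such that \(E\) is trivial on an open neighborhood \(O_\nu\) of each \(Z_\nu\). For \(i=(\nu,a,\pm)\) write \(Z_i=Z_\nu\) and \(O_i=O_\nu\). Choose oriented orthonormal frames \(\phi_i(p)\colon\im\HH\to E_p\) over \(O_i\), and put \(e_i=\phi_i\bj\). We require that \(\phi_{i'}=\phi_i\), and that \(e_{(\nu,1,\pm)}\) is orthogonal to \(e_{(\nu,2,\pm)}\). Let \(\xi_i=\xi_{i'}\) be a section of \(E\) that is supported in \(O_i\) and equals \(e_i\) on \(Z_i\). Finally, fix a smooth function \(\mathsf s\colon(0,\infty)\to[0,\infty)\) with \(\mathsf s(\beta)=1/\beta\) near \(0\) and \(\mathsf s(\beta)=0\) for \(\beta\geq1\).

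\begin{definition}
A \emph{datum} \(\fd=(g,\eta,(\beta_i)_{i\in\cI})\) consists of the following.
\begin{itemize}
\item A metric \(g\) on \(V\) that is the chosen one on \(\widehat U\) and on the ends.
\item A holonomy perturbation \(\eta\) of the ASD equation, as in \cite[\S2]{Don87} and \cite[\S3]{Kro}. Its loops lie in a compact part of \(V\). We require that the form \(\eta(A)\) is supported in \(X\), and that \(\sup_A\|\eta(A)\|_{L^2}^2<1/8\ell\).
\item Smooth functions \(\beta_i\colon Z\to\R\) that are negative outside \(O_i\).
\end{itemize}
The datum is \emph{separating} if \(\beta_i>1\) on \(Z_i\) for every \(i\).
\end{definition}

Any two data are joined by a path of data. Any two separating data are joined by a path of separating data.

\subsubsection*{Solutions}
Consider triples \((p,\iota,A)\). Here \(p\in Z\), the map \(\iota\colon E_p\to\im\HH\) is an oriented isometry, and \(A\) is a finite-energy solution of \(F_A^+=\eta(A)\) on the trivial \(SU(2)\)-bundle over \(V\), with trivial limits on \(M\). Gauge transformations act on \(\iota\) through their value at \(o\). We shall use three conditions:
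\begin{itemize}
\item[(a\(_i\))] \(\hol_A(a_i)=\exp(\iota\xi_i(p))\);
\item[(b\(_i\))] \(\hol_A(x_i(s))=\exp(\frac\pi4\iota e_i(p))\), where \(s=\mathsf s(\beta_i(p))\);
\item[(c\(_i\))] \((\iota\phi_i(p))^{-1}\Theta_i(A)\in SO(3)\) is a rotation by \(\pi\).
\end{itemize}
They have codimensions 3, 3 and 1.

\begin{definition}
A triple is a \emph{solution} for \(\fd\) if the following hold. It satisfies (a\(_i\)) for all \(i\). Each index \(i\) has one of the four types in the table. The charge \(\kappa(A)=\frac1{8\pi^2}\int\operatorname{tr}(F_A\wedge F_A)\) equals \(1/8\ell\) times the number of indices of type 1.
\[
\begin{array}{c|c|c|c}
\text{type}&\beta_i(p)&\text{limit on the $i$th end}&\text{further conditions}\\ \hline
0&<0&\theta_+&\text{none}\\
1&>0&\alpha&(\mathrm b_i),\ (\mathrm c_i)\\
\partial&=0&\theta_+&\text{none}\\
{*}&>0&\theta_+\text{ or }\theta_-&(\mathrm b_i)
\end{array}
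\]
We write \(\cN(\fd)\) for the set of solutions modulo gauge.
\end{definition}

Every \(p\) lies in some \(Z_\nu\), so two of the holonomies in (a\(_i\)) do not commute. Hence \(A\) is always irreducible. Also,
\begin{equation}\label{eq:energy}
\cE(A)=\kappa(A)+\frac1{4\pi^2}\|F_A^+\|_{L^2}^2<\frac{k+1}{8\ell}<1.
\end{equation}

We use three standard facts about instantons on manifolds with cylindrical ends and nondegenerate limits \cite[Chapters 3--5]{Don}. They continue to hold with holonomy perturbations \cite[\S3]{Kro}.
\begin{itemize}
\item[(G1)] With trivial limits and \(\kappa=0\), the moduli space has formal dimension \(-3(1-b_1+b^+)\). Gluing on an instanton with a \(d\)-dimensional moduli space, along a central flat connection, adds \(d+3\).
\item[(G2)] A sequence of solutions with energies bounded by a constant less than 1 has a subsequence that converges on compact sets, modulo gauge. Any lost energy is carried by chains of instantons that slide off the ends. On an end where no energy is lost, the convergence holds in the exponentially weighted norms.
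\item[(G3)] Let \(A_0\) be an irreducible regular solution, possibly in a family, with limit \(\theta_+\) on a prism end. The solutions close to the broken pair \((A_0,I)\) are parametrized by a neighborhood of \(A_0\) in its moduli space, a gluing parameter in \(SO(3)\), and the position \(T\gg0\) of the instanton. As \(T\to\infty\), they converge to \(A_0\) on compact sets and, after translation by \(T\), to \(I\). The convergence is \(C^1\) in the parameters.
\end{itemize}

\begin{lemma}\label{lem:dim}
For a generic datum, the solutions with prescribed types are cut out transversely. They form a manifold of dimension \(-m_\partial-3m_*\), where \(m_\partial\) and \(m_*\) are the numbers of indices of types \(\partial\) and \(*\). For a generic path between two generic data, the same holds with the dimension raised by one.
\end{lemma}
\begin{proof}
Suppose first that all indices have type 0. The pair \((p,\iota)\) contributes \(3n+3\), the connection contributes \(-3(1-k+n)\) by (G1), and the conditions (a\(_i\)) contribute \(-3k\). The sum is zero. An index of type 1 adds 4 by (G1) and Lemma \ref{lem:prism}, and imposes four conditions. An index of type \(\partial\) imposes one condition. An index of type \(*\) imposes three; here the limit \(\theta_-\) gives the same dimension as \(\theta_+\), as one sees by tensoring with \(\lambda\).

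For transversality, choose the \(\beta_i\) so that their zero sets are in general position. Each path used in (a\(_i\)), (b\(_i\)) and (c\(_i\)) has a segment that belongs to none of the others. So these conditions cut out a submanifold of the space of all triples. Let \(\psi\) be a self-dual form in the cokernel of the equation on this submanifold, with \(\eta\) allowed to vary. Since \(A\) is irreducible, the perturbations are dense among forms supported in \(X\), and so \(\psi|_X=0\). It follows that \(d_A^*\psi=0\) away from the finitely many paths, and unique continuation gives \(\psi=0\). The Sard--Smale theorem completes the proof. The same argument makes the moduli spaces of irreducible connections regular before the conditions are imposed.
\end{proof}

\begin{lemma}\label{lem:compact}
Over a compact path of data, every sequence of solutions has a subsequence that converges on compact sets to a solution. The type of an index can change in the limit only in the following ways: from \(0\) to \(\partial\), from \(1\) to \(*\), or from \(1\) to \(\partial\). In the last case a copy of \(I\) slides off the end, at bounded distance from the loop in \textup{(b\(_i\))}.
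\end{lemma}
\begin{proof}
We may assume that the types are constant and that \((p,\iota)\) converges. By \eqref{eq:energy}, (G2) applies. By \eqref{eq:ell}, no energy is lost along \(M\). We also have \(k+1\leq4\ell-4\), so Lemma \ref{lem:prism} applies on the prism ends. Thus energy is lost on the \(i\)th end only if \(i\) has type 1, and then exactly one instanton, \(I\) or \(\lambda\otimes I\), slides off.

Condition (a\(_i\)) passes to the limit. If \(\beta_i(p)\) has a positive limit, then so does (b\(_i\)). In that case either the type is unchanged, or an instanton slides off and type 1 becomes type \(*\). Type 0 either persists or becomes \(\partial\), and type \(\partial\) persists.

It remains to consider \(\beta_i(p)\to0\) from above. The loop \(\{s\}\times c\) in (b\(_i\)) then goes to infinity, while the real part of its holonomy stays equal to \(\cos(\pi/4)\). This real part is \(0\) for \(\alpha\) and \(\pm1\) for \(\theta_\pm\), and it is negative along \(\lambda\otimes I\). So a copy of \(I\) slides off at bounded distance from the loop, and the limit has type \(\partial\).
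\end{proof}

By Lemmas \ref{lem:dim} and \ref{lem:compact}, \(\cN(\fd)\) is finite for generic \(\fd\), and only types 0 and 1 occur in it.

\begin{proposition}\label{prop:cob}
Let \((\fd_t)_{t\in[0,1]}\) be a generic path between generic data. Then \(\bigcup_t\{t\}\times\cN(\fd_t)\), with the topology of convergence on compact sets, is a compact topological 1-manifold with boundary \(\cN(\fd_0)\sqcup\cN(\fd_1)\).
\end{proposition}
\begin{proof}
The space is compact by Lemma \ref{lem:compact}. By Lemma \ref{lem:dim}, type \(*\) does not occur, and at most one index has type \(\partial\). The solutions with types 0 and 1 only form a 1-manifold. So it suffices to show that the space is an open arc near a point \(z\) at which an index \(i\) has type \(\partial\).

Drop the restriction on the sign of \(\beta_i\), keeping the limit \(\theta_+\) on the \(i\)th end and all the other conditions. By transversality, we obtain near \(z\) a smooth arc on which \(\beta_i\) is a coordinate. The half with \(\beta_i\leq0\) belongs to our space.

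By Lemma \ref{lem:compact}, the other nearby points have \(i\) of type 1 and are close to the broken pair formed by \(z\) and \(I\). They are therefore described by (G3). Along \(\gamma_i\), the holonomy of a glued connection converges to the product of the holonomies of the two pieces and the gluing parameter. So \(\rho=(\iota\phi_i(p))^{-1}\Theta_i(A)\in SO(3)\) serves as the gluing parameter. Regard the position \(s\) of the loop in (b\(_i\)) as a large free variable, and put \(r=s-T\). By \eqref{eq:hol} and (G3), as \(s\to\infty\) the equations (b\(_i\)) and (c\(_i\)) converge in \(C^1\) to
\[
\exp\bigl(\tfrac\pi2f(r)\,\rho\bj\bigr)=\exp\bigl(\tfrac\pi4\bj\bigr),\qquad \rho\text{ is a rotation by }\pi.
\]
The first equation says that \(r=0\) and \(\rho\bj=\bj\), and it is transverse because \(f'>0\). The circle of rotations about \(\bj\) meets the surface of rotations by \(\pi\) transversely in one point. So the limiting system has a unique solution \((r,\rho)\), and this solution is transverse.

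The one remaining equation is \(\beta_i=1/s\), and \(\beta_i\) is a coordinate on the arc. By the implicit function theorem, there is exactly one nearby solution for each large \(s\). It depends continuously on \(s\) and tends to \(z\). These solutions form the second half of an arc through \(z\).
\end{proof}

\begin{proposition}\label{prop:odd}
For every generic datum \(\fd\), the set \(\cN(\fd)\) has an odd number of elements.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:cob}, we may assume that all the \(\beta_i\) are negative everywhere. Then all limits are trivial and \(\kappa=0\). Let \(\widetilde{\mathcal B}\) be the Hilbert manifold of connections with these limits and this charge, modulo gauge transformations that are trivial at \(o\). The group \(G=SO(3)\) acts on \(\widetilde{\mathcal B}\). Let \(P\) be the frame bundle of \(E\), that is, the space of pairs \((p,\iota)\).

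The parity of \(\cN(\fd)\) is the mod 2 Euler number of the Fredholm section \(F_A^+-t\eta(A)\) over
\[
\{(p,\iota,A)\in P\times\widetilde{\mathcal B}\;:\;\hol_A(a_i)=\exp(t\,\iota\xi_i(p))\text{ for all }i\}/G
\]
at \(t=1\). The zero sets for \(t\in[0,1]\) form a compact set, by (G2) and the argument of Lemma \ref{lem:compact}. So we may compute the Euler number at \(t=0\). There the space is \(P\times_G\mathcal C\), where \(\mathcal C\subset\widetilde{\mathcal B}\) is defined by \(\hol_A(a_i)=1\).

Since \(\kappa=0\), the zeros of \(F_A^+\) on \(\mathcal C\) are flat. They form the space \(\mathcal R=\operatorname{Hom}(\pi,SU(2))\), where \(\pi\) is the quotient of \(\pi_1(V)\) by the \(a_i\) and by the fundamental groups of the ends. This group is a quotient of \(\pi_1(X\cup U)\), so \(H_1(\pi;\Z_2)=0\).

At the trivial connection \(\theta\), the linearization has kernel \(H^1(\pi;\R)\otimes\mathfrak{su}(2)=0\) and cokernel \(H^+(V)\otimes\mathfrak{su}(2)\). So \(\theta\) is isolated in \(\mathcal R\). It gives a copy of \(Z\) in the zero set, with obstruction bundle \(E^{\oplus n}\). By \eqref{eq:w3}, this contributes 1.

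It remains to show that the compact set \(\mathcal R'=\mathcal R\setminus\{\theta\}\) contributes 0. Choose an equivariant finite-dimensional reduction of \(F_A^+\) near \(\mathcal R'\). It consists of a \(G\)-manifold \(N\), a representation \(F\) with \(\dim F-\dim N=3n\), and an equivariant map \(\psi\colon N\to F\) with \(\psi^{-1}(0)=\mathcal R'\). Pull back the Thom class of \(F\) to \(H_G^*(N,N\setminus\mathcal R';\Z_2)\) and integrate over \(N\). This gives a class \(\chi\in H^{3n}(BG;\Z_2)\), and the contribution of \(\mathcal R'\) is \(\langle\chi(E),[Z]\rangle\).

Let \(g_1,\dots,g_m\) be loops that generate \(\pi\). No representation in \(\mathcal R'\) is central, because \(H_1(\pi;\Z_2)=0\). So after shrinking \(N\), the imaginary parts of the holonomies along the \(g_a\) define a nowhere-zero equivariant map \(N\to\mathfrak{su}(2)^m\). Hence \(w_3^m=0\) in \(H_G^*(N;\Z_2)\). Integration is linear over \(H^*(BG;\Z_2)\), so \(w_3^m\chi=0\). But \(H^*(BG;\Z_2)=\Z_2[w_2,w_3]\) has no zero divisors, and therefore \(\chi=0\).
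\end{proof}

\subsection{Proof of Theorem \ref{thm:Y}}
\begin{proof}[Proof of Theorem \ref{thm:Y}]
Let \(\ell\) satisfy \eqref{eq:ell}, and suppose that \(X\) is an equivariant filling of \(Y_{n,\ell}\sqcup M\) with \(b^+(X)\leq n\). By Lemma \ref{lem:paste}(3), we may assume that \(b^+(X)=n\). Arrange that the extension is a product near \(\partial X\), and glue it to \(\sigma\). We obtain a diffeomorphism \(\Phi\) of \(V\) that is an isometry on \(\widehat U\) and on the ends.

Let \((p,\iota,A)\) be a solution for a separating datum. Choose \(\nu\) with \(p\in Z_\nu\), and put \(i=(\nu,1,+)\) and \(j=(\nu,2,+)\). Since \(\beta_i(p),\beta_j(p)>1\), conditions (b\(_i\)) and (b\(_j\)) hold with \(s=0\). Thus
\[
\hol_A(x_i)^2=\iota e_i(p),\qquad\hol_A(x_j)^2=\iota e_j(p).
\]
These are orthogonal imaginary quaternions, so they anticommute. The perturbation vanishes on \(K\), and the energy is less than \(\epsilon_K\) by \eqref{eq:ell} and \eqref{eq:energy}. Lemma \ref{lem:sign} now gives \(D(A)\neq0\).

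For a generic separating datum \(\fd\), let \(n_\pm(\fd)\in\Z_2\) be the number of solutions with \(\pm D>0\). The function \(D\) is continuous under convergence on compact sets. So along a generic path of separating data, its sign is constant on each component of the 1-manifold in Proposition \ref{prop:cob}. It follows that \(n_+(\fd)\) and \(n_-(\fd)\) do not depend on \(\fd\).

Now put \(\Phi^*\fd=(\Phi^*g,\Phi^*\eta,(\beta_{i'})_{i\in\cI})\). The map \(\Phi\) fixes \(o\), and it carries the paths and the end with index \(i\) to those with index \(i'\). We also have \(\phi_{i'}=\phi_i\) and \(\xi_{i'}=\xi_i\). Hence \(\Phi^*\fd\) is again a generic separating datum, and \((p,\iota,A)\mapsto(p,\iota,\Phi^*A)\) is a bijection from \(\cN(\fd)\) to \(\cN(\Phi^*\fd)\). It reverses the sign of \(D\). Therefore
\[
n_+(\fd)=n_-(\Phi^*\fd)=n_-(\fd),
\]
and \(\cN(\fd)\) has an even number of elements. This contradicts Proposition \ref{prop:odd}.
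\end{proof}

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:comb} and of the corollaries}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Put \(m=2(12n+4)^2\). First choose \(Y'=Y_{n+m,\ell'}\), with \(\ell'\) large enough for Theorem \ref{thm:Y} with \(\mathcal M=\emptyset\). Then choose \(Y''=Y_{n,\ell}\), with \(\ell\) large enough for \(\mathcal M=\{-Y'\}\). Let \(Y=Y''\#(-Y')\). It bounds a contractible manifold by Lemma \ref{lem:contractible}.

By Lemma \ref{lem:paste}(1), an equivariant filling of \(Y\) gives an equivariant filling \(X\) of \(Y''\sqcup-Y'\) with the same \(b^\pm\). Theorem \ref{thm:Y} shows that \(b^+(X)>n\). Next, \(-X\) fills \(-Y''\sqcup Y'\). By Lemma \ref{lem:contractible}, \(Y''\) has an equivariant filling with \(b^+=m\), whatever the value of \(\ell\). Gluing it to \(-X\) gives an equivariant filling of \(Y'\) with \(b^+=b^-(X)+m\). This number exceeds \(n+m\), so \(b^-(X)>n\). In particular no homology ball is an equivariant filling, and \((Y,\tau)\) is a strong cork.
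\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comb}]
Define \(Y_j=Y_{j,\ell_j}\) inductively, taking \(\ell_j\) large enough for Theorem \ref{thm:Y} with \(n=j\) and \(\mathcal M=\{\pm Y_1,\dots,\pm Y_{j-1}\}\). After reversing orientation if necessary, we may assume that \(a_j>0\). Given an equivariant filling, split its boundary into summands by Lemma \ref{lem:paste}(1). Cap all but one of the copies of \(Y_j\) with the manifold \(U\) of Lemma \ref{lem:contractible}. This does not change \(b^+\), and Theorem \ref{thm:Y} applies to the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gen}]
We first show that a sum of two \(n\)-stably trivial pairs is \(n\)-stably trivial. Suppose that \(\tau_a\) extends over \(B_a\#n(S^2\times S^2)\) for \(a=1,2\). Up to isotopy, \(\tau_1\#\tau_2\) is a composite \(\tau_1'\tau_2'\), where \(\tau_a'\) is supported in the \(a\)th summand and is isotopic to \(\tau_a\) on \(\partial B_a\). Each \(\tau_a'\) extends over \((B_1\natural B_2)\#n(S^2\times S^2)\), by the identity on the other ball. So the composite extends too.

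Hence any pair that is equivariantly homology cobordant to a sum of \(n\)-stably trivial pairs has an equivariant filling with \(b^+=b^-=n\). Theorem \ref{thm:comb} rules this out for the stated linear combinations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exotic}]
In the proof of the main theorem of \cite{AR}, Akbulut and Ruberman construct a homology cobordism \(T\) from \(Y\) to a manifold \(Y^*\) with three properties. First, \(\pi_1(Y)\to\pi_1(T)\) is an isomorphism. Second, \(T\cup T'\cong Y\times[0,1]\) rel boundary for some \(T'\). Third, every diffeomorphism of \(Y^*\) extends to a diffeomorphism of \(T\) that is the identity on \(Y\).

By the first property, \(C\cup_{\mathrm{id}}T\) and \(C\cup_\tau T\) are contractible, so they are homeomorphic by \cite{Fre}. Suppose that they become diffeomorphic after connected sum with \(X'\). By the third property, we may take the diffeomorphism to be the identity on \(Y^*\). Attaching \(T'\) then shows that \(\tau\) extends over \(C\#X'\), contrary to Theorem \ref{thm:main}.
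\end{proof}

\section{Appendix}\label{sec:appendix}
Here we prove Lemma \ref{lem:prism}. The argument is the usual one with the McKay graph; compare \cite{KN}.

\begin{proof}[Proof of Lemma \ref{lem:prism}]
Lift the instanton to \(\HH\setminus0\). By removal of singularities, it extends to a \(\Gamma\)-invariant instanton on \(S^4\) of charge \(d\), where \(0<d<4\ell-4\). Let \(E_0\) and \(E_\infty\) be the representations of \(\Gamma\) on the fibers over \(0\) and \(\infty\). They are the holonomies of the limits at \(s=+\infty\) and \(s=-\infty\), respectively. Write \(Q\) for the defining representation of \(\Gamma\), which is the holonomy of \(\alpha\). By hypothesis, \(E_0\) is \(Q\), \(1\oplus1\) or \(\lambda\oplus\lambda\).

The coupled Dirac operator on negative spinors has no cokernel, by the Weitzenb\"ock formula. So its kernel \(R\) is a \(d\)-dimensional representation of \(\Gamma\). The positive and negative spinors are \(1\oplus1\) and \(Q\) at \(0\), and they are \(Q\) and \(1\oplus1\) at \(\infty\). At both points \(\det_\R(1-\gamma)=(2-\operatorname{tr}_Q\gamma)^2\). The Atiyah--Bott fixed point formula \cite{AB} therefore gives
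\begin{equation}\label{eq:mckay}
(2-Q)\,R=E_\infty-E_0
\end{equation}
in the representation ring of \(\Gamma\).

The McKay graph of \(\Gamma\) has a chain of two-dimensional representations \(Q=Q_1,Q_2,\dots,Q_{2\ell-1}\). The characters \(1\) and \(\lambda\) are attached to \(Q_1\), and two other characters are attached to \(Q_{2\ell-1}\). The coefficient of a vertex \(w\) on the left of \eqref{eq:mckay} is twice its multiplicity in \(R\), minus the sum of the multiplicities of its neighbors. It follows that
\begin{itemize}
\item[(\(\dagger\))] if \(w\) does not occur in \(E_0\) and some neighbor of \(w\) occurs in \(R\), then \(w\) occurs in \(R\).
\end{itemize}

Suppose that \(R\) contains a vertex other than \(1\) and \(\lambda\). By (\(\dagger\)), it then contains all of \(Q_2,\dots,Q_{2\ell-1}\). This gives \(d\geq4\ell-4\), which is excluded. So \(R\) is a sum of copies of \(1\) and \(\lambda\). Applying (\(\dagger\)) to \(w=Q\) shows that \(E_0=Q\). The coefficient of \(Q\) in \eqref{eq:mckay} is \(-d\) on the left and at least \(-1\) on the right, so \(d=1\). Thus \(R\) is \(1\) or \(\lambda\), and \(E_\infty=R\oplus R\).

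An instanton of charge one on \(S^4\) is determined by its center and scale \cite{AHS}. Invariance forces the center to be \(0\), and changing the scale is a translation of the cylinder. Since the connection is irreducible, two lifts of the action of \(\Gamma\) differ by a character with values in \(\{\pm1\}\). So the lift is determined by \(E_\infty\), and the instanton is \(I\) or \(\lambda\otimes I\).

Finally, the second cohomology of the deformation complex vanishes on \(S^4\) \cite{AHS}, and so does its invariant part. The invariant part of the first cohomology is spanned by the change of scale. This proves regularity and gives the dimension.
\end{proof}

\end{document}
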